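\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newtheorem{algo}{Algorithm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator{\diag}{diag}

\title{The Optimal Number of Linear System Solves\\ for Linear Programming and Basis Pursuit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
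ADMM, reweighted least squares and interior point methods access the constraint matrix through linear systems with diagonal weights. We determine how many such systems a deterministic method must solve when it chooses the weights and right-hand sides adaptively and all other computation is free. For linear programs with $n$ variables, halving the duality gap from a perfectly centered point takes $\Theta(\sqrt n)$ solves. The factor $\sqrt n$ in the complexity of interior point methods is therefore optimal among all methods of this kind, whether or not they follow a central path. For basis pursuit and $\ell_\infty$ minimization with relative accuracy $\eps$, the answer is $\min\{\sqrt n,(n/\eps)^{1/3}\}$ up to logarithmic factors. The upper bound comes from a new primal-dual method, which improves on the earlier bound of order $n^{1/3}\eps^{-2/3}$. As a byproduct, the known exponent for $\ell_\nu$ minimization is shown to be optimal for every $\nu\in(1,\infty)$.
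\end{abstract}

\section{Introduction}
This paper studies the linearly constrained convex problem
\begin{equation}\label{prob}
\Phi^*(A):=\min_x\ \Phi(x)\quad\text{s.t.}\quad Ax=b,
\end{equation}
where $A\in\RR^{m\times n}$ and $\Phi$ is a simple closed convex function. We focus on two cases. In linear programming, $\Phi$ is a linear function plus the indicator of the cone $\RR^n_+$. In basis pursuit, $\Phi(x)=\|x\|_1$.

Zhu, Chen, Zhang and Wen \cite{ZCZW} placed PDHG, Chambolle--Pock, OGDA and the linearized augmented Lagrangian method in one primal-dual family with an $\cO(1/N)$ ergodic rate. These methods only multiply by $A$ and $A^\T$, and with that access the rate cannot be improved in high dimension \cite{Nem,OX}. Their main competitors pay for a linear system in each iteration, typically of the form
\begin{equation}\label{kkt}
x+DA^\T y=v,\qquad Ax=r,
\end{equation}
where $D$ is a positive diagonal matrix. In the $\ell_1$ experiments of \cite{ZCZW}, ADMM with exact subproblems and an adaptive penalty showed no clear advantage over the cheaper methods. It is natural to ask how much exact solves can gain at best, if every coordinate has its own penalty and the penalties may change at will.

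Two upper bounds have shaped this question. Interior point methods halve the duality gap of a linear program with $\cO(\sqrt n)$ solves, a bound that goes back to Renegar \cite{Ren}. The randomized method of Lee and Sidford \cite{LS} replaces $n$ by $m$ up to logarithms, which is no gain when $m$ is proportional to $n$. For moderate accuracy, the reweighting technique of Christiano et al.\ \cite{CKMST} lowers the exponent to $1/3$. For $\ell_1$ and $\ell_\infty$ problems, Ene and Vladu \cite{EV} use $\tO(n^{1/3}\eps^{-2/3}+\eps^{-2})$ solves. For $\ell_\infty$ regression, Carmon et al.\ \cite{Ball} use $\tO(n^{1/3}\eps^{-2/3})$, and Jambulapati, Liu and Sidford \cite{JLS} replace $n$ by the rank. For $\ell_\nu$ minimization, Adil et al.\ \cite{AKPS} obtain the exponent $|\nu-2|/(2\nu+|\nu-2|)$.

The lower bounds we know of do not show that these exponents are necessary. Those for interior point methods restrict the steps or the trajectory \cite{TY,NT,DNT,AGV}. The lower bound in \cite{Ball} concerns general convex functions given by a ball oracle. The bounds in \cite{Nem,OX,KS} allow matrix-vector products but no solves; see also \cite{DK} on the oracle complexity of packing and covering programs. To our knowledge, no lower bound polynomial in $n$ was known for arbitrary methods built on \eqref{kkt}. Our contributions are the following.

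\begin{itemize}
\item For linear programming, every deterministic method needs $\Omega(\sqrt n)$ solves to halve the duality gap, even from a point on the central path and with $AA^\T=I$ (Theorem~\ref{thm:lp}). This matches the short-step interior point method up to a constant.
\item For basis pursuit and $\ell_\infty$ minimization, every deterministic method needs $\Omega(\min\{\sqrt n,(n/\eps)^{1/3}\})$ solves (Theorem~\ref{thm:bplower}).
\item A new primal-dual method attains this bound up to logarithmic factors (Theorem~\ref{thm:upper}). It lowers the dependence on the accuracy from $\eps^{-2/3}$ to $\eps^{-1/3}$.
\item The exponent of \cite{AKPS} is necessary for every $\nu\in(1,\infty)$ (Theorem~\ref{thm:nu}).
\end{itemize}
The lower bounds are black-box results for deterministic methods. They do not cover randomized methods or methods that read the entries of $A$ directly.

\subsection{Notations}
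The symbol $\|\cdot\|$ is the Euclidean norm, and $\|x\|_D^2=x^\T Dx$. We write $\one$ for the all-ones vector and $\one_S$ for the indicator vector of an index set $S$. Products and quotients of two vectors are entrywise. Logarithms are natural, and $\tO$ hides powers of $\log(n/\eps)$. We shorten $\Phi^*(A)$ to $\Phi^*$ when $A$ is fixed.

\subsection{Basic assumptions}
The following assumptions hold throughout.
\begin{assumption}
The matrix $A$ has full row rank and \eqref{prob} has an optimal solution. A method is given $m$, $n$, $b$ and $\Phi$. It learns about $A$ only by submitting \emph{queries} $(D,v,r)$, each answered by the solution $(x,y)$ of \eqref{kkt}.
\end{assumption}
\begin{assumption}\label{ass:det}
Methods are deterministic. Each query, and the output, is an arbitrary function of the given data and the earlier answers. Arithmetic is exact, and only queries are counted.
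\end{assumption}

\section{Primal-dual methods with exact subproblems}

\subsection{The information in one solve}
System \eqref{kkt} has a unique solution, with $y=(ADA^\T)^{-1}(Av-r)$. The answer also reveals $A^\T y=D^{-1}(v-x)$. In particular, a query with $r=0$ produces the decomposition
\begin{equation}\label{split}
v=\xi+D\eta,\qquad \xi\in\ker A,\quad \eta\in\range A^\T .
\end{equation}
After some queries, a method thus knows subspaces $X\subseteq\ker A$ and $Y\subseteq\range A^\T$. A vector $q\perp Y$ might still lie in $\ker A$, and a vector $p\perp X$ might still lie in $\range A^\T$. If $\ip pq\ne0$, at most one of these is true, but the method does not yet know which. One well-chosen query forces every surviving pair with a large inner product to be far from $(q,p)$.

\begin{lemma}\label{lem:cut}
Let \eqref{split} hold with $v=q+Dp$. If $q'\perp\eta$ and $p'\perp\xi$, then
\[
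2\ip{q'}{p'}\le\|q'-q\|_{D^{-1}}^2+\|p'-p\|_D^2 .
\]
\end{lemma}
\begin{proof}
Since $\xi\perp\eta$, we have $\ip{q'}{p'}=\ip{q'-\xi}{p'-\eta}$. This is at most
\[
\tfrac14\|D^{-1/2}(q'-\xi)+D^{1/2}(p'-\eta)\|^2
=\tfrac14\|D^{-1/2}(q'-q)+D^{1/2}(p'-p)\|^2,
\]
and the claim follows from $\|f+g\|^2\le2\|f\|^2+2\|g\|^2$.
\end{proof}

This is the monotonicity argument behind Douglas--Rachford splitting \cite{EB}, and it drives our upper bound. The lower bounds rest on a converse, Lemma~\ref{lem:split}, which says that a move of comparable size lets a pair survive any query.

\subsection{Methods covered by the model}\label{sec:covered}
All our hard instances satisfy $AA^\T=I$, so the lower bounds apply to the following methods and to any deterministic combination of them.

\medskip\noindent\textbf{First-order primal-dual methods.} When $AA^\T=I$, the query $(I,v,0)$ returns $y=Av$ and the query $(I,0,r)$ returns $x=A^\T r$. An iteration of any method in \cite{ZCZW} therefore costs $\cO(1)$ queries.

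\medskip\noindent\textbf{ADMM and reweighted least squares.} The vector $x$ in \eqref{kkt} is the projection of $v$ onto $\{x:Ax=r\}$ in the norm $\|\cdot\|_{D^{-1}}$. This is a weighted least squares step. It is also the ADMM subproblem with diagonal penalty $D^{-1}$ when $\Phi$ is split from the constraint.

\medskip\noindent\textbf{Augmented Lagrangian methods with Newton steps.} When $AA^\T=I$, we have $ADA^\T+\rho^{-1}I=A(D+\rho^{-1}I)A^\T$. Regularized systems are thus queries as well, even if $D$ has zero entries.

\medskip\noindent\textbf{Interior point methods.} We use the following standard result \cite[Chapter 5]{Wri}. Let $(x,y,s)$ be strictly feasible for a standard-form linear program with $n$ variables and its dual. Suppose $\|xs-\mu\one\|\le0.4\mu$, where $\mu=x^\T s/n$, and put $\mu'=(1-0.4/\sqrt n)\mu$. Then the Newton step
\begin{equation}\label{newton}
A\Delta x=0,\qquad A^\T\Delta y+\Delta s=0,\qquad s\,\Delta x+x\,\Delta s=\mu'\one-xs
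\end{equation}
leads to a strictly feasible point with the same properties and with $\mu'$ in place of $\mu$. The query $(\diag(x/s),\,\mu'\one/s-x,\,0)$ returns $(\Delta x,-\Delta y)$.

\section{The lower bounds}

\subsection{Preliminary results}
We use a resisting oracle, in the tradition of \cite{Nem}. It answers queries without fixing $A$ and keeps one pair $(q,p)$ alive until the end. The usual rotation argument is unavailable, because neither $\Phi$ nor the set of diagonal weights is rotation invariant. The next lemma takes its place.

\begin{lemma}\label{lem:split}
Let $X\perp Y$ be subspaces of $\RR^n$ with $\dim(X+Y)\le n-3$. Let $p\perp X$, $q\perp Y$ and $v\in\RR^n$. Suppose that $f$ and $g$ are orthogonal to each other and to $X+Y+\spn\{p,q,v\}$, and that
\[
\|f\|\,\|g\|\ge2|\ip pq| .
\]
Then there is a decomposition $v=\xi+\eta$ such that $X'=X+\spn\{\xi\}$ and $Y'=Y+\spn\{\eta\}$ satisfy
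\[
X'\perp Y',\qquad p+f\perp X',\qquad q+g\perp Y' .
\]
Moreover, $\ip{p+f}{q+g}=\ip pq$.
\end{lemma}
\begin{proof}
The last claim is immediate. Let $H=(X+Y)^\perp$, and use subscripts for orthogonal projections. Since $p=p_Y+p_H$ and $q=q_X+q_H$, we have $\ip{p_H}{q_H}=\ip pq$. The vectors $f,g$ lie in $H$ and are orthogonal to $p_H,q_H,v_H$. Put $P=p_H+f$ and $Q=q_H+g$. For all real $s,t$,
\begin{align*}
\|tq_H-sp_H\|^2&=\|sp_H+tq_H\|^2-4st\ip pq\\
&\le\|sp_H+tq_H\|^2+s^2\|f\|^2+t^2\|g\|^2=\|sP+tQ\|^2 .
\end{align*}
Hence $sP+tQ\mapsto\ip{v_H}{tq_H-sp_H}$ is a well-defined linear functional on $\spn\{P,Q\}$ of norm at most $\|v_H\|$. Represent it by a vector in that span. As $\dim H\ge3$, we can add a vector of $H$ orthogonal to $P$ and $Q$ to obtain $\hat v\in H$ with
\[
\|\hat v\|=\|v_H\|,\qquad \ip{\hat v}P=-\ip{v_H}P,\qquad \ip{\hat v}Q=\ip{v_H}Q .
\]
Set $\xi=v_X+(v_H+\hat v)/2$ and $\eta=v_Y+(v_H-\hat v)/2$. The three equalities give, in order, $\xi\perp\eta$, $p+f\perp\xi$ and $q+g\perp\eta$. The remaining relations $\xi\perp Y$, $\eta\perp X$, $p+f\perp X$ and $q+g\perp Y$ hold by construction.
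\end{proof}

To apply Lemma~\ref{lem:split} many times, we need increments with a large Euclidean norm that move little mass. Spikes on single coordinates have this property. The next lemma makes most spikes orthogonal to a given subspace by a small correction. Its proof is in the appendix.

\begin{lemma}\label{lem:spike}
Let $Z\subseteq\RR^n$ be a subspace of dimension at most $k$, where $k\ge1$. Let $I$ be a nonempty index set and put $\tau=k/|I|$. For at least half of the indices $i\in I$, there is a vector $c^i$ supported on $I$ with
\[
\one_{\{i\}}-c^i\perp Z,\qquad \|c^i\|_\infty\le4\tau,\qquad \|c^i\|\le4\sqrt\tau .
\]
\end{lemma}

Fix an integer $N\ge1$ and put
\[
B:=\frac n{250N}.
\]
Call a pair $(J,h)$ \emph{admissible} if $J$ is a positive integer, $h\ge1$ and $Jh\le B$. Each increment will consist of $J$ spikes of height $h$ and a correction. Define
\[
\cW(J,h):=\{w=\one+h\one_S+u:\ |S|\le NJ,\ \|u\|_\infty\le1,\ \one^\T w=n\}.
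\]
Every $w\in\cW(J,h)$ satisfies $0\le w\le(h+2)\one$ and $\|w\|_1=n$. To stay in this set, we freeze the coordinates that have drifted too far, as in the walks of discrepancy theory \cite{LM}.

\begin{lemma}\label{lem:walk}
Let $(J,h)$ be admissible. Suppose that for $k=1,\dots,N$ we receive a subspace $Z_k$ of dimension at most $5N$ and an index set $I_k$ with $|I_k|\ge n/2$, possibly depending on our earlier replies. Then we can reply in each round with a vector $\delta^k$ supported on $I_k$ such that
\[
\delta^k\perp Z_k,\qquad \|\delta^k\|\ge\tfrac12h\sqrt J,\qquad \one+\delta^1+\dots+\delta^k\in\cW(J,h).
\]
\end{lemma}
\begin{proof}
All replies will be orthogonal to $\one$. After $k$ rounds we maintain $\delta^1+\dots+\delta^k=h\one_S+u$ with
\[
|S|=kJ,\qquad \|u\|_\infty\le1,\qquad \|u\|^2\le3kB .
\]
For $k=0$, take $S=\emptyset$ and $u=0$. In round $k+1$, let $I=\{j\in I_{k+1}\setminus S:|u_j|\le1/2\}$. We have $|S|\le NB=n/250$, and at most $4\|u\|^2\le12n/250$ coordinates satisfy $|u_j|>1/2$. Hence $|I|\ge n/4$.

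Apply Lemma~\ref{lem:spike} to $I$ and $Z_{k+1}+\spn\{\one,u\}$, with the dimension bound $7N$, so that $\tau\le28N/n$. It supplies at least $n/8\ge J$ indices. Let $S'$ consist of $J$ of them, and set
\[
c=h\sum_{i\in S'}c^i,\qquad \delta^{k+1}=h\one_{S'}-c .
\]
Then $\delta^{k+1}$ is supported on $I$ and orthogonal to $Z_{k+1}$, $\one$ and $u$. By the triangle inequality,
\[
\|c\|_\infty\le4\tau B\le\tfrac{112}{250}<\tfrac12,\qquad \|c\|^2\le16\tau B^2\le2B .
\]
The first bound gives $\|\delta^{k+1}\|\ge(h-\frac12)\sqrt J\ge\frac12h\sqrt J$. It also gives $\|u-c\|_\infty\le1$, because $c$ is supported on $I$. From $\delta^{k+1}\perp u$ we get $|\ip uc|=h|\ip u{\one_{S'}}|\le B/2$, so $\|u-c\|^2\le\|u\|^2+3B$. The invariant therefore holds with $S\cup S'$ and $u-c$.
\end{proof}

We can now build the resisting oracle. All our lower bounds follow from the next statement.

\begin{proposition}\label{prop}
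Let $2N+1\le m\le n-N-1$, and let $(J_1,h_1)$ and $(J_2,h_2)$ be admissible. Let $a,q^0,p^0\in\RR^n$ and $\alpha,\beta\in\RR$ satisfy
\begin{equation}\label{budget}
8|\ip{p^0}{q^0}|\le|\alpha\beta|\,h_1h_2\sqrt{J_1J_2}.
\end{equation}
For every method that makes fewer than $N$ queries, there are matrices $A_1,A_2\in\RR^{m\times n}$ with orthonormal rows and vectors $w_i\in\cW(J_i,h_i)$ with the following properties.
\begin{enumerate}
\item[(i)] $A_1a=A_2a=:b$, and on input $b$ the method receives the same answers from $A_1$ and $A_2$.
\item[(ii)] $q^0+\alpha(w_1-\one)\in\ker A_1$ and $p^0+\beta(w_2-\one)\in\range A_2^\T$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first answer the extra query $(I,a,0)$ and give the $y$-part of the answer to the method as $b$. There are then at most $N$ queries in total. Note that $N\le n/250$ by admissibility.

We maintain subspaces $X,Y\subseteq\RR^n$, vectors $p,q$, and a linear isometry $U$ from a subspace of $\RR^m$ onto $Y$. The map $U$ is the part of $A^\T$ fixed so far. After $k$ queries we require
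\begin{equation}\label{inv}
X\perp Y,\quad p\perp X,\quad q\perp Y,\quad \ip pq=\ip{p^0}{q^0},\quad \dim X\le k,\quad \dim Y\le2k .
\end{equation}
Initially $X=Y=\{0\}$, $p=p^0$ and $q=q^0$. We run two copies of Lemma~\ref{lem:walk}, one for each admissible pair, and answer a query $(D,v,r)$ in three steps.

\emph{Step 1.} If $r$ is outside the domain of $U$, take its normalized component orthogonal to that domain. Extend $U$ by mapping this vector to a unit vector orthogonal to $X+Y+\spn\{q\}$, and enlarge $Y$ accordingly. The orthogonality relations in \eqref{inv} persist, and $\dim(X+Y)\le3N-2\le n-3$.

\emph{Step 2.} Define
\[
\tilde X=D^{-1/2}X,\quad \tilde Y=D^{1/2}Y,\quad \tilde q=D^{-1/2}q,\quad \tilde p=D^{1/2}p,\quad \tilde v=D^{-1/2}(v-Ur).
\]
This scaling preserves the first four relations in \eqref{inv}. The subspace $Z=\tilde X+\tilde Y+\spn\{\tilde p,\tilde q,\tilde v\}$ has dimension at most $3N+1\le5N-1$. Let $d$ be a median of the diagonal entries of $D$.

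The first copy of Lemma~\ref{lem:walk} gives $\delta_1\perp D^{-1/2}Z$ supported on $\{i:D_{ii}\le d\}$. Put $g=\alpha D^{-1/2}\delta_1$. The second copy gives $\delta_2\perp D^{1/2}(Z+\spn\{g\})$ supported on $\{i:D_{ii}\ge d\}$. Put $f=\beta D^{1/2}\delta_2$. Then $f$ and $g$ are orthogonal to each other and to $Z$. By the choice of supports and \eqref{budget},
\[
\|f\|\,\|g\|\ge|\alpha\beta|\,\|\delta_1\|\,\|\delta_2\|\ge\tfrac14|\alpha\beta|\,h_1h_2\sqrt{J_1J_2}\ge2|\ip{\tilde p}{\tilde q}| .
\]

\emph{Step 3.} Lemma~\ref{lem:split} yields $\tilde v=\tilde\xi+\tilde\eta$. Put $\xi=D^{1/2}\tilde\xi$ and $\eta=D^{-1/2}\tilde\eta$, so that $v-Ur=\xi+D\eta$. Add $\xi$ to $X$ and $\eta$ to $Y$, and replace $(q,p)$ by $(q+\alpha\delta_1,\,p+\beta\delta_2)$. By Lemma~\ref{lem:split}, this restores \eqref{inv}. If $Y$ has grown, extend $U$ isometrically onto it, which is possible since $\dim Y\le2N<m$. Answer with $x=Ur+\xi$ and $y=U^{-1}\eta$.

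At the end, $q=q^0+\alpha(w_1-\one)$ and $p=p^0+\beta(w_2-\one)$ with $w_i\in\cW(J_i,h_i)$. By \eqref{inv} and the bounds on $m$, there are $m$-dimensional subspaces $R_1,R_2$ with
\[
Y\subseteq R_1\subseteq(X+\spn\{q\})^\perp,\qquad Y+\spn\{p\}\subseteq R_2\subseteq X^\perp .
\]
Let $A_i^\T$ be an isometry from $\RR^m$ onto $R_i$ that extends $U$. Then (ii) holds. Every answer is correct for both matrices, since
\[
A_ix=A_iA_i^\T r+A_i\xi=r,\qquad x+DA_i^\T y=Ur+\xi+D\eta=v .
\]
For the first query this gives $b=A_ia$, which completes the proof of (i).
\end{proof}

\subsection{Lower bound for linear programming}
Consider the linear program and its dual
\begin{equation}\label{lp}
\min\{\one^\T x:\ Ax=b,\ x\ge0\},\qquad \max\{b^\T y:\ A^\T y+s=\one,\ s\ge0\},\qquad b=A\one .
\end{equation}
The point $(x,y,s)=(\one,0,\one)$ lies on the central path and has duality gap $n$. Thus $0\le\Phi^*\le n$ is known without any query. The next theorem shows that $N$ queries can shorten this interval only by a fraction $\cO(N/\sqrt n)$.

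\begin{theorem}\label{thm:lp}
Let $N\ge1$, $\gamma:=750N/\sqrt n\le1$ and $2N+1\le m\le n-N-1$. For every method that makes fewer than $N$ queries, there are two instances of \eqref{lp} with orthonormal rows on which it has the same input and output, and for which
\[
\Phi^*(A_1)\le\gamma n,\qquad \Phi^*(A_2)\ge(1-\gamma)n .
\]
Consequently, for $m=\lfloor n/2\rfloor$, each of the following tasks takes $\Theta(\sqrt n)$ queries in the worst case:
\begin{enumerate}
\item[(a)] finding a feasible primal-dual pair with gap at most $n/2$;
\item[(b)] estimating $\Phi^*$ within $n/4$.
\end{enumerate}
\end{theorem}
\begin{proof}
Here $B=3\sqrt n/\gamma\ge1$. Apply Proposition~\ref{prop} with both pairs equal to $(1,B)$ and with
\[
a=\one,\qquad p^0=q^0=(1-\gamma)\one,\qquad \alpha=\beta=-\gamma .
\]
Condition \eqref{budget} holds because $8(1-\gamma)^2n\le9n=\gamma^2B^2$.

Since $\one-\gamma w_1\in\ker A_1$, the point $\gamma w_1\ge0$ is feasible for $A_1$, and its value is $\gamma n$. Since $p=\one-\gamma w_2\in\range A_2^\T$, every $x$ feasible for $A_2$ satisfies
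\[
\one^\T x\ge p^\T x=p^\T\one=(1-\gamma)n .
\]
If $N<\sqrt n/3000$, the two optimal values differ by more than $n/2$, so (b) fails on one instance. A solution of (a) gives a solution of (b) by taking the midpoint of the two objective values. Conversely, $\lceil2\sqrt n\rceil$ steps \eqref{newton} solve (a).
\end{proof}

Task (b) asks for no feasible point. The theorem therefore also applies to infeasible methods whose guarantee bounds the absolute error in the objective, such as those in \cite{ZCZW}.

\begin{remark}
Theorem~\ref{thm:lp} gives the bound $\Omega(\sqrt n)$ already for $m=\lceil\sqrt n\rceil$, whereas the randomized method of \cite{LS} uses about $\sqrt m$ solves. For such small $m$, no deterministic method in our model can match it. We do not know whether randomization helps when $m$ is proportional to $n$.
\end{remark}

\subsection{Lower bound for basis pursuit}
For basis pursuit the dual vector lies in a box. This limits the height of the spikes on one side and changes the exponent.

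\begin{theorem}\label{thm:bplower}
Let $m=\lfloor n/2\rfloor$ and $\eps\in(0,1]$, and let $\Phi$ be $\|\cdot\|_1$ or $\|\cdot\|_\infty$. Suppose that a method returns a number in $[\Phi^*,(1+\eps)\Phi^*]$ on every instance with $AA^\T=I$. Then on some such instance it makes at least
\[
N=\Big\lfloor\tfrac1{6000}\min\{\sqrt n,(n/\eps)^{1/3}\}\Big\rfloor
\]
queries.
\end{theorem}
\begin{proof}
Assume that $N\ge1$ and that the method makes fewer than $N$ queries. We have $B\ge24\max\{\sqrt n,(\eps n^2)^{1/3}\}$. Put $h=\min\{B,1/\eps\}$ and $J=\lfloor B/h\rfloor\ge B/(2h)$. The pairs $(1,B)$ and $(J,h)$ are admissible, and
\[
Bh\sqrt J\ge\sqrt{B^3h/2}\ge\sqrt{24^3/2}\;n\ge64n .
\]
With these pairs, \eqref{budget} holds whenever $|\alpha\beta|=\eps/2$ and $|\ip{p^0}{q^0}|\le4\eps n$. Also, since $h+2\le3/\eps$,
\begin{equation}\label{box}
\|\one-\tfrac\eps2w\|_\infty\le1\qquad\text{for all }w\in\cW(J,h).
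\end{equation}

For $\Phi=\|\cdot\|_1$, take $(J_1,h_1)=(1,B)$, $(J_2,h_2)=(J,h)$ and
\[
a=(1+4\eps)\one,\quad q^0=4\eps\one,\quad \alpha=-1,\quad p^0=(1-\tfrac\eps2)\one,\quad \beta=-\tfrac\eps2 .
\]
Then $a-w_1\in\ker A_1$, so $\Phi^*(A_1)\le\|w_1\|_1=n$. Moreover $p=\one-\frac\eps2w_2\in\range A_2^\T$, so \eqref{box} gives
\[
\Phi^*(A_2)\ge p^\T a=(1-\tfrac\eps2)(1+4\eps)n>(1+\eps)n .
\]

For $\Phi=\|\cdot\|_\infty$, exchange the two pairs and take
\[
a=(1+2\eps)\one,\quad q^0=\tfrac52\eps\one,\quad \alpha=\tfrac\eps2,\quad p^0=\one,\quad \beta=1 .
\]
Then $\one-\frac\eps2w_1$ is feasible for $A_1$, so $\Phi^*(A_1)\le1$ by \eqref{box}. Since $w_2\in\range A_2^\T$, we have $\Phi^*(A_2)\ge w_2^\T a/\|w_2\|_1=1+2\eps$.

In both cases $\Phi^*(A_2)>(1+\eps)\Phi^*(A_1)$, so the common output is wrong for one of the two matrices.
\end{proof}

\section{The matching upper bound}
We now give a method for basis pursuit that attains the bound of Theorem~\ref{thm:bplower}. Its core is a decision procedure. Let $n\ge9$, $a\in\RR^n$ and $\frac1{2n}\le\eps\le1$. The procedure finds one of the following:
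\begin{equation}\label{alt}
x\in a+\ker A\ \text{ with }\ \|x\|_1\le1+\eps,\qquad\text{or}\qquad
\eta\in\range A^\T\ \text{ with }\ \|\eta\|_\infty\le1\le a^\T\eta .
\end{equation}

Let $E=[I,-I]\in\RR^{n\times2n}$. We write primal candidates as $Ez$, with $z$ in the unit simplex. To a dual candidate $p$ with $\|p\|_\infty\le1$ we attach the slack $s=s(p):=(1+\eps)\one-E^\T p\in[\eps,3]^{2n}$. For subspaces $X$ and $Y$, the candidates not yet excluded form the polytope
\[
\cC(X,Y):=\{(z,p):\ z\ge0,\ \one^\T z=1,\ a-Ez\perp Y,\ \ \|p\|_\infty\le1,\ a^\T p\ge1+\eps,\ p\perp X\}.
\]
On this set,
\begin{equation}\label{gap}
\ip{a-Ez}p\ge1+\eps-\ip{z}{E^\T p}=\ip zs\ge\eps .
\end{equation}
With $\theta=1/\log(2n)\le1/2$, define the potential
\[
F(z,p):=\sum_{j=1}^{2n}\omega_j,\qquad \omega_j:=(z_j^2s_j)^{(1-\theta)/3}.
\]
It is jointly concave, because the exponents of $z_j$ and $s_j$ sum to less than one. On $\cC(X,Y)$ it satisfies
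\begin{equation}\label{range}
\eps^{1/3}\le F(z,p)\le(2n)^\theta\Big(\sum_jz_j^{1/3}(z_js_j)^{1/3}\Big)^{1-\theta}\le e\,(2n\ip zs)^{1/3}\le e\,(6n)^{1/3}.
\end{equation}
The first inequality uses $\omega_j\ge\eps^{1/3}z_j$. The next two use H\"older's inequality and $2n\ip zs\ge1$.

\begin{algo}\label{alg}
Start with $X=Y=\{0\}$ and repeat the following steps.
\begin{enumerate}
\item If some $x\in a+X$ has $\|x\|_1\le1+\eps$, return $x$. If some $\eta\in Y$ has $\|\eta\|_\infty\le1\le a^\T\eta$, return $\eta$.
\item Let $(z,p)$ maximize $F$ over $\cC(X,Y)$. Let $\bar\xi\in X$ and $\bar\eta\in Y$ be Lagrange multipliers of the constraints $p\perp X$ and $a-Ez\perp Y$.
\item Put $K=\frac17(\eps/n)^{1/3}F(z,p)$ and $D=\diag(d_i+d_{n+i})_{i=1}^n$, where
\[
d_j=\begin{cases}z_j/s_j,&\omega_j\ge K,\\ z_j\sqrt{K/(s_j\omega_j)},&\omega_j<K.\end{cases}
\]
\item With one query, compute the decomposition $a-Ez+Dp=\xi+D\eta$ of \eqref{split}.
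\item Set $X=\spn\{\bar\xi,\xi\}$ and $Y=\spn\{\bar\eta,\eta\}$.
\end{enumerate}
\end{algo}

Only Step 4 involves $A$. Each test in Step 1 has at most two unknowns, and Step 2 is a separable problem with at most six coupling constraints. Compressing the past into the multipliers is a device from level methods \cite{BN}.

By induction, $X\subseteq\ker A$ and $Y\subseteq\range A^\T$, so any output satisfies \eqref{alt}. We next check that the steps are well defined.

\begin{lemma}\label{lem:well}
If Step 1 does not stop, then Step 2 is well defined and $z>0$. Moreover, $\ip{\nabla F(z,p)}{(z'-z,p'-p)}\le0$ for all $(z',p')\in\cC(\spn\{\bar\xi\},\spn\{\bar\eta\})$.
\end{lemma}
\begin{proof}
By linear programming duality, the failure of both tests means that
\[
\max\{a^\T p:\|p\|_\infty\le1,\ p\perp X\}>1+\eps,\qquad \min\{\|u\|_1:a-u\perp Y\}<1 .
\]
Hence the compact set $\cC(X,Y)$ contains a point with $z>0$. A maximizer cannot have $z_j=0$, since moving toward that point would then increase $F$ with infinite slope. So $F$ is differentiable at the maximizer. The constraints are linear, so the KKT conditions hold with some $\bar\xi\in X$ and $\bar\eta\in Y$. The same conditions are KKT conditions over $\cC(\spn\{\bar\xi\},\spn\{\bar\eta\})$, which gives the last claim.
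\end{proof}

The next lemma shows that each query reduces the maximal potential by a fixed factor.

\begin{lemma}\label{lem:descent}
Let $(z,p)$ and $(z',p')$ be the maximizers in two consecutive iterations, with values $F$ and $F'$. Then
\[
F'\le F-\frac{\theta K}{150}=\Big(1-\frac\theta{1050}\Big(\frac\eps n\Big)^{1/3}\Big)F .
\]
\end{lemma}
\begin{proof}
Put $s'=s(p')$, $\zeta_j=z_j'/z_j$, $\sigma_j=s_j'/s_j$ and
\[
\Delta_j:=\omega_j\big[(\sqrt{\zeta_j}-1)^2+(\sqrt{\sigma_j}-1)^2\big].
\]
We first bound $\sum_j\Delta_j$ by the decrease of the potential. For weights $\lambda_i>0$ that sum to one and numbers $t_i\ge0$, the AM--GM inequality applied to $\sqrt{t_i}$ gives the known refinement \cite{Ald}
\[
\sum_i\lambda_it_i-\prod_it_i^{\lambda_i}\ge\sum_i\lambda_it_i-\Big(\sum_i\lambda_i\sqrt{t_i}\Big)^2=\sum_{i<l}\lambda_i\lambda_l(\sqrt{t_i}-\sqrt{t_l})^2 .
\]
Apply it with $\lambda=(\frac23(1-\theta),\frac13(1-\theta),\theta)$ and $t=(\zeta_j,\sigma_j,1)$, multiply by $\omega_j$, and sum over $j$. Together with Lemma~\ref{lem:well}, this yields
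\[
F-F'\ge F+\ip{\nabla F(z,p)}{(z'-z,p'-p)}-F'\ge\frac\theta6\sum_j\Delta_j .
\]
Suppose that the lemma fails. Then
\begin{equation}\label{small}
\sum_j\Delta_j<K/25\qquad\text{and}\qquad F'\ge F/2 .
\end{equation}

By Step 5, $a-Ez'\perp\eta$ and $p'\perp\xi$. Inequality \eqref{gap}, Lemma~\ref{lem:cut} and the Cauchy--Schwarz inequality give
\begin{equation}\label{move}
2\ip{z'}{s'}\le\|E(z'-z)\|_{D^{-1}}^2+\|p'-p\|_D^2\le\sum_j\Gamma_j,
\end{equation}
where $\Gamma_j:=(z_j'-z_j)^2/d_j+d_j(s_j'-s_j)^2$. We bound $\Gamma_j$ in the two cases of Step 3.

If $\omega_j\ge K$, then $\Delta_j/\omega_j\le1/25$, so $\sqrt{\zeta_j}$ and $\sqrt{\sigma_j}$ lie in $[\frac45,\frac65]$. Hence
\[
\Gamma_j=z_js_j\big[(\zeta_j-1)^2+(\sigma_j-1)^2\big]\le\tfrac1{25}(\tfrac{11}5)^2z_js_j\le(\tfrac45)^4z_js_j\le z_j's_j' .
\]

If $\omega_j<K$, then $\sqrt{\zeta_j}+1\le2+\sqrt{\Delta_j/\omega_j}\le\frac{11}5\sqrt{K/\omega_j}$. Using also $s_j,s_j'\le3$, we get
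\begin{align*}
(z_j'-z_j)^2&=z_j^2(\sqrt{\zeta_j}-1)^2(\sqrt{\zeta_j}+1)^2\le5Kz_j^2\Delta_j/\omega_j^2,\\
(s_j'-s_j)^2&=s_j(\sqrt{\sigma_j}-1)^2\big(\sqrt{s_j'}+\sqrt{s_j}\big)^2\le12s_j\Delta_j/\omega_j .
\end{align*}
Therefore
\[
\Gamma_j\le17\sqrt K\,\frac{z_j\sqrt{s_j}}{\omega_j^{3/2}}\,\Delta_j=17\sqrt K\,(z_j^2s_j)^{\theta/2}\Delta_j\le17\cdot3^{1/4}\sqrt K\,\Delta_j\le25\sqrt K\,\Delta_j .
\]

Substituting both cases into \eqref{move} and using \eqref{small} gives $\ip{z'}{s'}<K^{3/2}$. On the other hand, \eqref{gap}, \eqref{range} and \eqref{small} give
\[
\ip{z'}{s'}^2\ge\eps\cdot\frac{(F')^3}{2e^3n}\ge\frac{\eps F^3}{16e^3n}\ge\frac{\eps F^3}{343n}=K^3,
\]
which is a contradiction.
\end{proof}

\begin{theorem}\label{thm:upper}
Let $n\ge9$ and $\eps\in(0,1]$, and let $\Phi$ be $\|\cdot\|_1$ or $\|\cdot\|_\infty$. There is a deterministic method that, for every $A$ of full row rank and every $b$, returns $x$ with $Ax=b$ and $\Phi(x)\le(1+\eps)\Phi^*$ after
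\[
\cO\big(\min\{\sqrt n,(n/\eps)^{1/3}\}\log^3(n/\eps)\big)
\]
queries.
\end{theorem}
\begin{proof}
We may assume $b\ne0$. The query $(I,0,b)$ gives the least-norm solution $a\in\range A^\T$. First let $\Phi=\|\cdot\|_1$, so that $\|a\|\le\Phi^*$. We find a feasible $x$ and a vector $\eta\in\range A^\T$ with $\|\eta\|_\infty\le1$ and $\|x\|_1\le(1+\eps)a^\T\eta$. This suffices because $a^\T\eta\le\Phi^*$.

\emph{The case $\eps\ge n^{-1/2}$.} Start from $x=a$ and $\eta=a/\|a\|_\infty$. The ratio $R=\|x\|_1/a^\T\eta$ is then at most $\sqrt n$. While $R>1+\eps$, put
\[
\lambda=R^{1/3}a^\T\eta,\qquad \eps'=\min\{1,R^{1/3}-1\},
\]
and run Algorithm~\ref{alg} on $a/\lambda$ with accuracy $\eps'$. This is allowed since $\eps'\ge\eps/6\ge1/(2n)$. By \eqref{range} and Lemma~\ref{lem:descent}, the run ends after $\cO((n/\eps)^{1/3}\log^2n)$ queries. After rescaling, it gives either a feasible $x$ with $\|x\|_1\le R^{1/3}\lambda$ or a new $\eta$ with $a^\T\eta\ge\lambda$. In both cases the ratio falls to at most $R^{2/3}$, so $\cO(\log n)$ runs suffice.

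\emph{The case $\eps<n^{-1/2}$.} Apply the steps \eqref{newton} to $\min\{\one^\T z:AEz=b,\ z\ge0\}$, starting from $z=2\|a\|\one+\frac12E^\T a$, $y=0$ and $s=\one$. This point satisfies the hypothesis of Section~\ref{sec:covered} with $\mu=2\|a\|$, and its gap is at most $4n\Phi^*$. Each step costs one query, since $E\diag(z/s)E^\T$ is diagonal. After $\cO(\sqrt n\log(n/\eps))$ steps the gap is at most $\eps\Phi^*/2$, and we take $x=Ez$ and $\eta=A^\T y$.

\emph{The $\ell_\infty$ norm.} By duality, $1/\Phi^*$ is the minimum of $\|\cdot\|_1$ over $a/\|a\|^2+L$, where $L=\range A^\T\cap\{a\}^\perp$ and $L^\perp=\ker A+\spn\{a\}$. The least-norm point of this affine set is $a/\|a\|^2$. Beyond that point, the method above needs only decompositions $v=\xi+D\eta$ with $\xi\in L$ and $\eta\in L^\perp$.

To obtain one, use two queries to write $D^{-1}v=\xi_1+D^{-1}\eta_1$ and $a=\xi_2+D^{-1}\eta_2$ as in \eqref{split}. Then $a^\T\eta_2=\|\eta_2\|_{D^{-1}}^2>0$. With $t=a^\T\eta_1/a^\T\eta_2$, the required vectors are $\xi=\eta_1-t\eta_2$ and $\eta=\xi_1-t\xi_2+ta$.

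The method thus returns $\eta\in L^\perp$ with $\|\eta\|_\infty\le1$ and $\lambda:=a^\T\eta/\|a\|^2\ge1/((1+\eps)\Phi^*)$. The point $x=\eta/\lambda$ lies in $a+\ker A$ and satisfies $\|x\|_\infty\le(1+\eps)\Phi^*$.
\end{proof}

\section{A byproduct: the optimal exponent for $\ell_\nu$ minimization}
Proposition~\ref{prop} also applies to smooth norms. For $\nu\in(1,\infty)$, put
\[
\kappa:=\frac{|\nu-2|}{2\nu+|\nu-2|}.
\]
For fixed $\nu$, the method of \cite{AKPS} solves \eqref{prob} with $\Phi=\|\cdot\|_\nu$ using $\tO(n^\kappa)$ weighted least squares problems. This exponent is necessary already for a constant-factor approximation.

\begin{theorem}\label{thm:nu}
Let $m=\lfloor n/2\rfloor$ and $\Phi=\|\cdot\|_\nu$. A method that returns a number in $[\Phi^*,2\Phi^*]$ on every instance with $AA^\T=I$ makes at least $N=\lfloor n^\kappa/54000\rfloor$ queries on some such instance.
\end{theorem}
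\begin{proof}
Assume that $N\ge1$ and that the method makes fewer than $N$ queries. Then $B\ge216n^{1-\kappa}$. Let $\nu'$ be the conjugate exponent of $\nu$ and put $\bar\nu=\min\{\nu,\nu'\}$, so that $1/\bar\nu+1/2=1/(1-\kappa)\ge1$. The pairs $(1,B^{1/\bar\nu})$ and $(\lfloor B\rfloor,1)$ are admissible, and
\[
B^{1/\bar\nu}\sqrt{\lfloor B\rfloor}\ge B^{1/(1-\kappa)}/\sqrt2\ge152n .
\]
Hence \eqref{budget} holds with $a=20\cdot\one$, $q^0=19\cdot\one$, $\alpha=-1$, $p^0=\one$ and $\beta=1$.

Every $w\in\cW(1,B^{1/\bar\nu})$ satisfies $\|w\|_{\bar\nu}\le2n^{1/\bar\nu}+(NB)^{1/\bar\nu}\le3n^{1/\bar\nu}$, and every $w\in\cW(\lfloor B\rfloor,1)$ satisfies $\|w\|_\infty\le3$. Use the first pair for $w_1$ if $\nu\le2$, and for $w_2$ otherwise. In either case, $\|w_1\|_\nu\le3n^{1/\nu}$ and $\|w_2\|_{\nu'}\le3n^{1/\nu'}$. By Proposition~\ref{prop}, $w_1$ is feasible for $A_1$ and $w_2\in\range A_2^\T$. Therefore
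\[
\Phi^*(A_2)\ge\frac{w_2^\T a}{\|w_2\|_{\nu'}}\ge\frac{20}3n^{1/\nu}>2\Phi^*(A_1),
\]
and the common output is wrong for one of the two matrices.
\end{proof}

\section{Conclusions}
We have determined the number of diagonally weighted linear systems that a deterministic black-box method needs. It is $\Theta(\sqrt n)$ for halving the duality gap of a linear program. For basis pursuit it is $\min\{\sqrt n,(n/\eps)^{1/3}\}$ up to logarithmic factors. No deterministic rule for penalties, barriers or search directions can improve these exponents within the model.

Two questions remain open. The first is whether randomized methods can do better when $m$ is proportional to $n$. The second is whether the factor $\log(1/\eps)$ in the interior point bound is necessary together with $\sqrt n$. We have also not analyzed Algorithm~\ref{alg} in finite precision or tested it numerically.

\section*{Appendix}
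The following argument is a regularized form of Lewis's change of density \cite{Lew}.

\begin{proof}[Proof of Lemma~\ref{lem:spike}]
The restrictions to $I$ of the vectors in $Z$ form a subspace of some dimension $l\le k$. If $l=0$, take $c^i=0$. Otherwise, let $z_j\in\RR^l$, $j\in I$, be the rows of a matrix whose columns are a basis of this subspace. For invertible $M\in\RR^{l\times l}$, define
\[
G(M)=\sum_{j\in I}\sqrt{\|Mz_j\|^2+\tau^2}-\log|\det M| .
\]
The $z_j$ span $\RR^l$, so the sum grows at least linearly in the norm of $M$. Hence $G(M)\to\infty$ when $M$ is unbounded or $\det M\to0$, and $G$ has a minimizer $M$.

Put $u_j=Mz_j$ and $t_j=\sqrt{\|u_j\|^2+\tau^2}$. Differentiating $G$ along $M+\lambda HM$ at $\lambda=0$, for all matrices $H$, shows that
\begin{equation}\label{iso}
\sum_{j\in I}\frac{u_ju_j^\T}{t_j}\quad\text{is the $l\times l$ identity matrix.}
\end{equation}
Taking traces gives $\sum_jt_j=\sum_j(\|u_j\|^2+\tau^2)/t_j\le l+|I|\tau\le2k$. So at least half of the indices $i\in I$ satisfy $\|u_i\|\le t_i\le4\tau$.

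For such an $i$, set $c^i_j=\ip{u_j}{u_i}/t_j$ for $j\in I$, and $c^i_j=0$ otherwise. By \eqref{iso}, $\sum_jc^i_ju_j=u_i$. Hence $\sum_jc^i_jz_j=z_i$, which means that $\one_{\{i\}}-c^i\perp Z$. Finally, $|c^i_j|\le\|u_i\|\le4\tau$, and \eqref{iso} gives
\[
\|c^i\|^2\le\frac1\tau\sum_{j\in I}\frac{\ip{u_j}{u_i}^2}{t_j}=\frac{\|u_i\|^2}\tau\le16\tau .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{AKPS} Adil, D., Kyng, R., Peng, R., Sachdeva, S.: Iterative refinement for $\ell_p$-norm regression. SODA (2019)
\bibitem{Ald} Aldaz, J.M.: Self-improvement of the inequality between arithmetic and geometric means. J. Math. Inequal. 3 (2009)
\bibitem{AGV} Allamigeon, X., Gaubert, S., Vandame, N.: No self-concordant barrier interior point method is strongly polynomial. STOC (2022)
\bibitem{BN} Ben-Tal, A., Nemirovski, A.: Non-Euclidean restricted memory level method for large-scale convex optimization. Math. Program. 102 (2005)
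\bibitem{Ball} Carmon, Y., Jambulapati, A., Jiang, Q., Jin, Y., Lee, Y.T., Sidford, A., Tian, K.: Acceleration with a ball optimization oracle. NeurIPS (2020)
\bibitem{CKMST} Christiano, P., Kelner, J.A., Madry, A., Spielman, D.A., Teng, S.-H.: Electrical flows, Laplacian systems, and faster approximation of maximum flow in undirected graphs. STOC (2011)
\bibitem{DNT} Deza, A., Nematollahi, E., Terlaky, T.: How good are interior point methods? Klee--Minty cubes tighten iteration-complexity bounds. Math. Program. 113 (2008)
\bibitem{DK} Diakonikolas, J., Kornowski, G.: Nearly-tight oracle complexity of packing and covering linear programs. arXiv:2611.30805 (2026)
\bibitem{EB} Eckstein, J., Bertsekas, D.P.: On the Douglas--Rachford splitting method and the proximal point algorithm for maximal monotone operators. Math. Program. 55 (1992)
\bibitem{EV} Ene, A., Vladu, A.: Improved convergence for $\ell_1$ and $\ell_\infty$ regression via iteratively reweighted least squares. ICML (2019)
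\bibitem{JLS} Jambulapati, A., Liu, Y.P., Sidford, A.: Improved iteration complexities for overconstrained $p$-norm regression. STOC (2022)
\bibitem{KS} Kornowski, G., Shamir, O.: The oracle complexity of simplex-based matrix games: linear separability and Nash equilibria. COLT (2025)
\bibitem{LS} Lee, Y.T., Sidford, A.: Solving linear programs with $\tO(\sqrt{\mathrm{rank}})$ linear system solves. arXiv:1910.08033 (2019)
\bibitem{Lew} Lewis, D.R.: Finite dimensional subspaces of $L_p$. Studia Math. 63 (1978)
\bibitem{LM} Lovett, S., Meka, R.: Constructive discrepancy minimization by walking on the edges. SIAM J. Comput. 44 (2015)
\bibitem{Nem} Nemirovsky, A.S.: Information-based complexity of linear operator equations. J. Complexity 8 (1992)
\bibitem{NT} Nesterov, Y.E., Todd, M.J.: On the Riemannian geometry defined by self-concordant barriers and interior-point methods. Found. Comput. Math. 2 (2002)
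\bibitem{OX} Ouyang, Y., Xu, Y.: Lower complexity bounds of first-order methods for convex-concave bilinear saddle-point problems. Math. Program. 185 (2021)
\bibitem{Ren} Renegar, J.: A polynomial-time algorithm, based on Newton's method, for linear programming. Math. Program. 40 (1988)
\bibitem{TY} Todd, M.J., Ye, Y.: A lower bound on the number of iterations of long-step primal-dual linear programming algorithms. Ann. Oper. Res. 62 (1996)
\bibitem{Wri} Wright, S.J.: Primal-Dual Interior-Point Methods. SIAM (1997)
\bibitem{ZCZW} Zhu, Z., Chen, F., Zhang, J., Wen, Z.: A unified primal-dual algorithm framework for inequality constrained problems. arXiv:2208.14196 (2022)
\end{thebibliography}

\end{document}
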